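\documentclass[11pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\gf}{\mathrm{GF}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Ac}{A_{\mbox{\tiny{C}}}}
\newcommand{\Prob}{\mathrm{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}
\title{On the Existence of Optimal Constant-Dimension Codes and $q$-Steiner Systems of Polynomial Length}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Constant-dimension codes (CDCs) protect random network coding against errors and erasures, and the CDCs that meet the packing bound are the $q$-Steiner systems $S_q(t,k,n)$. Keevash, Sah, and Sawhney proved that these exist when the divisibility conditions hold and $n$ exceeds an unspecified function of $q$ and $k$. In this paper we prove that $n\geq (qk)^C$ suffices for every $t$, where $C$ is an absolute constant. We then remove the assumption on $n$ altogether for almost all values of $t$: if $q\leq k$ and $t_0\leq t\leq k-\sqrt{k}$, where $t_0$ is an absolute constant, then an $S_q(t,k,n)$ exists if and only if the divisibility conditions hold. The proof replaces the usual random approximate packing by an exact algebraic one, built from Gabidulin codes and from determinants that simulate branching programs.
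\end{abstract}

\section{Introduction}\label{sec:intro}

In noncoherent network coding, a source that sends $k$ packets of length $n$ over $\gf(q)$ conveys a $k$-dimensional subspace of $\gf(q)^n$. A \emph{constant-dimension code} (CDC) is a set of such subspaces \cite{KK}. If its minimum injection distance is $d$, then a subspace of dimension $t=k-d+1$ lies in at most one codeword, which gives the packing bound \cite{WXS}. Liftings of maximum rank distance codes come within a constant factor of this bound \cite{KK,SKK}, and later constructions improve the factor (see \cite{ES,HK}). For fixed $q$ and $k$, the bound is asymptotically tight as $n$ grows \cite{BE}. A code that meets it exactly is a \emph{$q$-Steiner system} $S_q(t,k,n)$.

A basic question is \textbf{at which lengths} such optimal codes exist. Gadouleau and Yan \cite{GY}, for instance, give the lack of optimal constructions as a reason to analyze the decoder error probability (DEP) of suboptimal CDCs. The first nontrivial systems with $t\geq2$, of parameters $S_2(2,3,13)$, were found by computer \cite{BEOVW}. Keevash, Sah, and Sawhney \cite{KSS} then proved that the necessary divisibility conditions are sufficient for $n\geq n_0(q,k)$, without an explicit value of $n_0$. This leaves open what happens when the number of packets grows along with their length.

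This paper addresses that regime, and obtains the following results.
\begin{itemize}
\item For all $q$ and all $t<k$, the divisibility conditions are sufficient once $n\geq(qk)^C$, where $C$ is an absolute constant. The maximum cardinality of a CDC is thus determined exactly at every such length that satisfies them.

\item If $q\leq k$ and $t_0\leq t\leq k-\sqrt k$, where $t_0$ is an absolute constant, the divisibility conditions are sufficient for \textbf{every} $n$. For each $k\geq q$, this settles the existence problem completely for all but $O(\sqrt k)$ values of $t$.

\item As the main tool, we construct an algebra of polynomial dimension such that, in each of its modules, the $t$-dimensional subspaces that are independent over the algebra are covered exactly once by a CDC.
\end{itemize}
The proof is probabilistic in part, and we have not tried to optimize $C$ or $t_0$.

Our work differs from \cite{KSS} chiefly in how most codewords are chosen. There they come from a random greedy process. A codeword has $u\geq q^{t(k-t)}$ subspaces of dimension $t$, and there are at most $q^{kn}$ candidate codewords. Once half of the $t$-dimensional subspaces have been used in a random-like way, one expects at most $2^{-u}q^{kn}$ candidates to survive. Arguments of this kind therefore need $n$ to be exponential in $t(k-t)$, and the same applies to the search for codewords inside a sparse random set of subspaces. We replace both by algebra. The designs of Fazeli, Lovett, and Vardy \cite{FLV} do have polynomial length, but they cover each subspace a very large number of times.

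The rest of our proof owes much to the absorption method of Keevash \cite{K14,K24} and to its adaptation in \cite{KSS}. We take from these works the use of several algebraic structures on one space, the multiple covering from which Proposition~\ref{prop:algebra} starts, the notion of boundedness, the splitting and elimination of signed solutions, and greedy generating sets strengthened by independent copies. Lowering the index of a design by adding coordinates is known for set systems as block spreading (see \cite{Bl}). Our use of determinants for this purpose is inspired by the randomized encodings of Ishai and Kushilevitz \cite{IK}.

Section~\ref{sec:prelim} collects the background, and Section~\ref{sec:main} states the main results. Section~\ref{sec:algebraic} gives the algebraic construction, which Section~\ref{sec:correct} turns into a $q$-Steiner system. The longer proofs are in the Appendix.

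\section{Preliminaries}\label{sec:prelim}

\subsection{Constant-Dimension Codes and $q$-Steiner Systems}

Let $F=\gf(q)$, $V=F^n$, $1\leq t<k$, and $d=k-t+1$. In any vector space over $F$, we call the subspaces of dimensions $k$, $t$, and $t-1$ \emph{blocks}, \emph{faces}, and \emph{ridges}, respectively. A \emph{packing} is a set of blocks no two of which share a face, that is, a CDC with minimum injection distance at least $d$. The maximum cardinality of a packing in $V$ satisfies
\begin{equation}\label{eq:packing}
\Ac(q,n,k,d)\leq {n\brack t}\Big/{k\brack t},
\end{equation}
where ${n\brack t}$ is the Gaussian binomial. An $S_q(t,k,n)$ is a packing that covers every face, and so meets (\ref{eq:packing}). Counting its blocks through a fixed subspace shows that
\begin{equation}\label{eq:div}
{k-i\brack t-i}\ \mbox{ divides }\ {n-i\brack t-i}\qquad\mbox{for } 0\leq i<t.
\end{equation}
We call $n\geq k$ \emph{admissible} if (\ref{eq:div}) holds.

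A \emph{chain} is an integer-valued function $\Phi$ on blocks. Its boundary is the function $\partial\Phi(e)=\sum_{U\supseteq e}\Phi(U)$ on faces. We identify sets and multisets with their multiplicity functions, and say that a set of blocks \emph{tiles} a set $G$ of faces if its boundary is $G$. A function $\Phi$ on the blocks or faces of $V$ is \emph{$\beta$-bounded} if $\sum_{X\supseteq Y}|\Phi(X)|\leq\beta q^n$ for every ridge $Y$.

Ray-Chaudhuri and Singhi \cite{RCS} proved that, for given $q,t,k,n$ and every sufficiently large $\lambda$ such that ${k-i\brack t-i}$ divides $\lambda{n-i\brack t-i}$ for all $i\leq t$, some multiset of blocks covers each face exactly $\lambda$ times. Subtracting the solutions for two consecutive values of $\lambda$, we see that
\begin{equation}\label{eq:signed}
\mbox{if $n$ is admissible, then } \partial\Phi={\bf 1}\mbox{ for some chain }\Phi.
\end{equation}

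We also use the fact underlying Gabidulin codes \cite{Gab}: if $x_1,\ldots,x_t\in\gf(q^m)$ are linearly independent over $F$, the $t\times t$ \emph{Moore matrix} $(x_i^{q^{j-1}})$ is invertible.

\subsection{Branching Programs}

A quantity is \emph{polynomially bounded} if it is at most $(qk)^c$ for an absolute constant $c$. An algebraic branching program (ABP) over a commutative ring is an acyclic digraph with a source and a sink, whose edges are labeled by variables or constants. It computes the sum, over all paths from source to sink, of the product of the labels. Its size is its number of edges. A polynomial computed by an ABP of size $s$ is the determinant of a matrix of order $O(s)$ whose entries are variables or constants \cite{Val}. Conversely, the determinant of order $s$ has an ABP of size $s^{O(1)}$ \cite{MV}.

We call a function of polynomially many variables over $F$ \emph{simple} if each of its coordinates agrees with an ABP of polynomially bounded size. Determinants are simple, and so is every function of one variable, being a polynomial of degree less than $q$. Sums and products of polynomially many simple functions are simple. So is a composition of simple functions, since we may substitute programs for edge labels. We nest these operations only an absolutely bounded number of times.

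\begin{lemma}\label{lemma:simple}
For matrices ${\bf H}$ over $F$ of given polynomially bounded size, the indicator of $\mathrm{rk}({\bf H})\geq j$ and the reduced row echelon form (RREF) of ${\bf H}$ are simple.
\end{lemma}

\begin{IEEEproof}
If $\mathrm{rk}({\bf H})\geq j$, a $j\times j$ product ${\bf PHQ}$ with uniformly random ${\bf P},{\bf Q}$ is invertible with probability at least $\prod_{l\geq1}(1-q^{-l})^2>1/13$. By the union bound, some polynomially long list of pairs $({\bf P}_l,{\bf Q}_l)$ contains a successful pair for every such ${\bf H}$. The indicator is then $1-\prod_l\big(1-\det({\bf P}_l{\bf H}{\bf Q}_l)^{q-1}\big)$.

Whether column $c$ is the $i$-th pivot column depends only on the ranks of the first $c-1$ and the first $c$ columns. Hence the $i$-th pivot column ${\bf p}_i$ of ${\bf H}$, taken as zero if there is none, is simple. For $i\leq\mathrm{rk}({\bf H})$, entry $(i,c)$ of the RREF is the unique $\gamma\in F$ such that column $c$ minus $\gamma{\bf p}_i$ lies in the span of the other pivot columns. This is again a condition on ranks.
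\end{IEEEproof}

\section{Existence of Optimal CDCs}\label{sec:main}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every prime power $q$, all $1\leq t<k$, and every admissible $n\geq(qk)^C$, an $S_q(t,k,n)$ exists. In particular, equality holds in (\ref{eq:packing}).
\end{theorem}

The proof is completed in Section~\ref{sec:correct}. Since $C$ does not depend on $t$, the theorem applies to codes of high rate, for which $t$ is close to $k$.

\begin{corollary}
If $n-k+1$ is a prime greater than $(qk)^C$, then $\Ac(q,n,k,2)={n\brack k-1}/{k\brack 1}$.
\end{corollary}

\begin{IEEEproof}
Let $p=n-k+1$ and $2\leq j\leq k$. We have ${p+j-1\brack j-1}{p\brack 1}={p+j-1\brack j}{j\brack 1}$, and ${j\brack 1}$ is coprime to ${p\brack 1}$. This gives (\ref{eq:div}) for $t=k-1$ and $i=k-j$.
\end{IEEEproof}

When $t$ and $d$ are both large, the divisibility conditions alone force $n$ to be large.

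\begin{proposition}\label{prop:gap}
If $n>k$ is admissible, then $n-k\geq d^{r/2}$, where $r=\big\lfloor\min\{\frac{t-1}{32},\frac{\log_2d}{8}\}\big\rfloor$.
\end{proposition}

Appendix~\ref{app:gap} proves this by finite differences, in the spirit of the bounds on the least prime factor of a binomial coefficient in \cite{Kon}. The two results together leave no exceptional length.

\begin{theorem}\label{thm:spectrum}
There is an absolute constant $t_0$ such that, if $q\leq k$ and $t_0\leq t\leq k-\sqrt k$, then for every $n\geq k$ an $S_q(t,k,n)$ exists if and only if (\ref{eq:div}) holds.
\end{theorem}

\begin{IEEEproof}
The case $n=k$ is trivial. We have $d>\sqrt k>\sqrt{t_0}$, so $r\geq8C$ in Proposition~\ref{prop:gap} if $t_0$ is large enough. Every admissible $n>k$ then exceeds $k^{2C}\geq(qk)^C$, and Theorem~\ref{thm:main} applies.
\end{IEEEproof}

We remark that the parameters of a $q$-Steiner system determine its distance distribution \cite{KP}. The expressions in \cite{GY} therefore show that the DEP of these optimal codes over a symmetric operator channel depends neither on the transmitted codeword nor on the choice of the system.

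For $t=1$, Theorem~\ref{thm:main} is the classical existence of spreads, so we assume $t\geq2$ from now on.

\section{Algebraic Packings}\label{sec:algebraic}

\subsection{Determinants with Prescribed Values}

Let $R$ be a finite commutative $F$-algebra and let $f$ be an $F$-linear map into $R^{a\times at}$. For a face $e$ with basis $b_1,\ldots,b_t$, let $\det f(e)$ be the determinant of the $at\times at$ matrix obtained by stacking $f(b_1),\ldots,f(b_t)$. A change of basis multiplies it by the $a$-th power of an element of $F^*$, so it is well defined when $q-1$ divides $a$. The next lemma lets us prescribe these determinants on all the faces of a block at once, although there may be exponentially many.

\begin{lemma}\label{lemma:det}
Let $z$ map the faces of $F^k$ to $R$. Suppose an ABP of size $s$ over $R$ computes $z(e)$ from every ${\bf X}\in F^{tk\times k}$ whose row space is a face $e$. If $a\geq c_0ks^2$ is a multiple of $k(q-1)$, where $c_0$ is an absolute constant, then some $F$-linear map $f:F^k\to R^{a\times at}$ has $\det f(e)=z(e)$ for all $e$.
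\end{lemma}

The proof is in Appendix~\ref{app:det}.

\subsection{Tiling the Free Faces}

Let $\A$ be a finite $F$-algebra. Vectors $x_1,\ldots,x_l$ in a left $\A$-module are \emph{$\A$-independent} if $\sum\lambda_ix_i=0$ with $\lambda_i\in\A$ forces all $\lambda_i=0$. An $F$-subspace is \emph{free} if one, and hence each, of its bases is $\A$-independent.

\begin{proposition}\label{prop:algebra}
There is a self-injective $F$-algebra $\A$ of polynomially bounded dimension such that the free faces of $\A^t$ can be tiled by blocks. Moreover, $\A$ has two modules whose dimensions are coprime and polynomially bounded.
\end{proposition}

\begin{IEEEproof}
We start from a family of blocks covering each face several times, and use a determinant to decide which of these blocks a face belongs to. Let $\Lambda$ be the set of $t\times k$ matrices of rank $t$ over $F$, and let
\[
R=F[x]/\big(x^{1+t(t-1)/2}\big)\times\prod_{j=d}^k\gf(q^j).
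\]
Given $\iota\in\Lambda$ and $i\leq t$, record the $i-1$ entries of row $i$ in the pivot columns of the first $i-1$ rows. Reduce row $i$ modulo these rows, and read its remaining $k-i+1$ entries as an element of $\gf(q^{k-i+1})^*$. This is a bijection from $\Lambda$ to $F^{t(t-1)/2}\times\prod_j\gf(q^j)^*$. Adding a nonzero constant term for the first factor of $R$ gives a bijection $\eta:F^*\times\Lambda\to R^*$, which is simple by Lemma~\ref{lemma:simple}.

Choose a prime $m$ with $qk<m\leq2qk$ and let $K=\gf(q^m)$. Let ${\bf G}=(x_i^{q^{j-1}})\in K^{k\times t}$, where $x_1,\ldots,x_k$ are linearly independent over $F$. For every $\iota\in\Lambda$, the product $\iota{\bf G}$ is an invertible Moore matrix. Each face $\tau$ of $K^t\cong F^{mt}$ has a unique basis in RREF, which we view as a matrix ${\bf B}_\tau\in K^{t\times t}$. For $g\in\GL_t(K)$ and a face $e$ of $F^k$, put $\tau=e{\bf G}g$ and let $\iota_g(e)\in\Lambda$ be the basis of $e$ with $\iota_g(e){\bf G}g={\bf B}_\tau$. For a fixed $\tau$ with ${\bf B}_\tau$ invertible, the map
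\begin{equation}\label{eq:bijection}
\{(g,e):e{\bf G}g=\tau\}\to\Lambda,\qquad(g,e)\mapsto\iota_g(e)
\end{equation}
is a bijection, because $\iota$ determines $e$ as its row space and $g$ as $(\iota{\bf G})^{-1}{\bf B}_\tau$.

If ${\bf X}$ has row space $e$, the nonzero rows of the RREF of $({\bf XG}g\,|\,{\bf X})$ over $F$ are $({\bf B}_\tau\,|\,\iota_g(e))$. Hence $\eta(\gamma,\iota_g(e))$ is a simple function of ${\bf X}$, uniformly in $g$ and $\gamma\in F^*$. Lemma~\ref{lemma:det} gives a polynomially bounded $a$, which we may take coprime to $m$, and linear maps $f_{g,\gamma}:F^k\to R^{a\times at}$ with
\[
\det f_{g,\gamma}(e)=\eta(\gamma,\iota_g(e))\quad\mbox{for all faces } e.
\]

Let $\A=K\times R^{a\times a}$. It is a Frobenius algebra, hence self-injective \cite{Lam}, and it has the modules $K$ and $F^a$ of dimensions $m$ and $a$. We have $\A^t=K^t\times R^{a\times at}$, and a face is free exactly when stacking a basis gives an invertible matrix in both components. Consider the blocks
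\[
\{({\bf xG}g,\ f_{g,\gamma}({\bf x})h):{\bf x}\in F^k\},\qquad g\in\GL_t(K),\ \gamma\in F^*,\ h\in\SL_{at}(R).
\]
All their faces are free. Conversely, take a free face, with projection $\tau$ on $K^t$ and determinant $z\in R^*$ in the second component. By (\ref{eq:bijection}), exactly one triple $(g,e,\gamma)$ has $e{\bf G}g=\tau$ and $\eta(\gamma,\iota_g(e))=z$. Two invertible matrices with equal determinants differ by a unique $h\in\SL_{at}(R)$. Hence the face lies in exactly one of the blocks.
\end{IEEEproof}

We fix this algebra and write $\alpha=\dim_F\A$. In any $\A$-module, we call a submodule isomorphic to $\A^t$ a \emph{piece}. A free face $e$ lies in exactly one piece, namely $\A e$. Placing a copy of the above tiling in each piece therefore tiles all the free faces of the module. We call this packing the \emph{template}. Any free block can be inserted into it by a local change.

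\begin{lemma}\label{lemma:insert}
If $Q$ is a free block, the free faces of $\A Q$ have a tiling that contains $Q$.
\end{lemma}

\begin{IEEEproof}
Take the template of $\A^k=\A^t\oplus\A^{k-t}$, and one of its blocks inside $\A^t\oplus0$, with basis $s_1,\ldots,s_k$. Choose an $F$-linear map $\psi:\A^t\to\A^{k-t}$ that sends $s_1,\ldots,s_t$ to zero and $s_{t+1},\ldots,s_k$ to the unit vectors. The shear $(x,y)\mapsto(x,y+\psi(x))$ permutes the faces that project onto a free face of $\A^t$. These are exactly the free faces of the pieces that project onto $\A^t$. Shearing the blocks of these pieces thus gives another tiling of the free faces of $\A^k$, and the chosen block becomes a free one. A module isomorphism $\A^k\to\A Q$ takes it to $Q$.
\end{IEEEproof}

\subsection{Several Module Structures}

From now on $n\geq(qk)^C$, where $C$ is sufficiently large. The symbol $\Gamma$ stands for a quantity that depends only on $q,t,k,n$ and is at most $n^{(qk)^c}$ for an absolute constant $c$. Its value may change between occurrences. We put
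\[
N=7t\alpha,\qquad\rho=\lceil n^{3/4}\rceil,\qquad\theta=q^{-\rho/2}.
\]
By the choice of $C$, every polynomially bounded quantity below is at most $n^{1/100}$, and $\Gamma^N\leq q^{n^{1/4}}$.

One template misses the faces that are not free, so we give $V$ the structure of an $\A$-module in $N$ ways. We say \emph{$i$-free} for free in structure $i$, and write $\cT_i$ for the template of that structure. An \emph{$i$-flat} is an affine subspace of $V^t$ of the form
\[
\{(y_1+\lambda_1v,\ldots,y_t+\lambda_tv):v\in V\},
\]
where $y_l\in V$, and the $\lambda_l\in\A$ are not all zero and act in structure $i$. For example, the tuples $(y_1,\ldots,y_{t-1},v)$ extending a basis of a ridge form an $i$-flat for every $i$.

\begin{proposition}\label{prop:structures}
The $N$ structures can be chosen so that:
\begin{itemize}
\item[(a)] every face is $i$-free for some $i$;
\item[(b)] in each structure, every nonzero element of $\A$ acts with rank at least $\rho$;
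\item[(c)] for $i\neq j$, at most a fraction $\theta/N^2$ of the tuples in any $i$-flat span an $i$-free face that lies in a block of $\cT_j$ which is not $i$-free.
\end{itemize}
\end{proposition}

The proof is in Appendix~\ref{app:structures}. The \emph{level} of a face is the least $i$ for which it is $i$-free. All faces of blocks in $\cT_i$ have level at most $i$. Let $\cS_i$ consist of the blocks of $\cT_i$ that have a face of level exactly $i$.

\begin{corollary}\label{cor:excess}
The function $L={\bf 1}-\partial(\cS_1+\cdots+\cS_N)$ satisfies $|L(e)|\leq N$, and its support is $\theta$-bounded.
\end{corollary}

\begin{IEEEproof}
A face $e$ of level $i$ is covered once by $\cS_i$ and never by $\cS_j$ with $j<i$. If $L(e)\neq0$, then $e$ lies in a block of some $\cS_j$ with $j>i$. That block has a face of level $j$, so it is not $i$-free. Apply (c) to the flat of a ridge and sum over $i$ and $j$.
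\end{IEEEproof}

\section{From Algebraic Packings to $q$-Steiner Systems}\label{sec:correct}

We first cancel the error $L$ by a sparse chain, which may take negative values.

\begin{proposition}\label{prop:integral}
If $L$ is the boundary of a chain, $|L(e)|\leq N$ for all $e$, and the support of $L$ is $\theta$-bounded, then $L=\partial\Phi$ for a $q^{-\sqrt n/3}$-bounded chain $\Phi$.
\end{proposition}

The proof is in Appendix~\ref{app:integral}. We then remove this chain one level at a time. An \emph{$(i,\beta)$-state} consists of a packing $\cP$ and a $\beta$-bounded chain $\Phi$ such that:
\begin{itemize}
\item[(P1)] $\partial(\cP+\cS_1+\cdots+\cS_i+\Phi)={\bf 1}$;
\item[(P2)] all faces of blocks in the support of $\Phi$ have level at most $i$;
\item[(P3)] for $j\leq i$, at most a fraction $\beta$ of the tuples in any $j$-flat span a $j$-free face covered by $\cP$.
\end{itemize}

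\begin{proposition}\label{prop:step}
Let $1\leq i\leq N$ and $q^{-\sqrt n}\leq\beta\leq q^{-\sqrt n/4}$. If an $(i,\beta)$-state exists, then so does an $(i-1,\Gamma\beta)$-state.
\end{proposition}

The proof is in Appendix~\ref{app:step}.

\begin{IEEEproof}[Proof of Theorem~\ref{thm:main}]
By (\ref{eq:signed}), the function $L$ in Corollary~\ref{cor:excess} is a boundary. Proposition~\ref{prop:integral} thus gives an $(N,q^{-\sqrt n/3})$-state with $\cP=\emptyset$. Since $\Gamma^Nq^{-\sqrt n/3}\leq q^{-\sqrt n/4}$, we may apply Proposition~\ref{prop:step} $N$ times and reach a state with $i=0$. There (P2) forces $\Phi=0$, and (P1) reads $\partial\cP={\bf 1}$.
\end{IEEEproof}

\appendix

\subsection{Proof of Proposition \ref{prop:gap}}\label{app:gap}

\begin{IEEEproof}
We may assume $r\geq1$, so that $d\geq256$ and $t\geq33$. Put $x=n-k$. For $d\leq j\leq k$, condition (\ref{eq:div}) with $i=k-j$ says that $\prod_{l=d}^j(q^l-1)$ divides $\prod_{l=d}^j(q^{x+l}-1)$. As $j>6$, Zsigmondy's theorem \cite{Zs} gives a prime modulo which $q$ has order $j$. Hence $j$ divides $x+l$ for some $d\leq l\leq j$. In other words,
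\begin{equation}\label{eq:residue}
x\bmod(d+i)\leq i\qquad\mbox{for }0\leq i<t.
\end{equation}
Taking $i=0$ and $i=1$ gives $x=dy$ with $y\equiv0$ or $-1$ modulo $d+1$, so $x\geq d^2$. Define
\[
\Delta_s(h)=\sum_{j=0}^s(-1)^j\binom sj\frac{x}{d+jh}=\frac{s!\,h^sx}{\prod_{j=0}^s(d+jh)}.
\]
By (\ref{eq:residue}), this number is within $2^{s-1}sh/d$ of an integer whenever $sh<t$.

Suppose that $\Delta_s(1)\leq1/2$ for some $s\leq r$, and take the least such $s$. Since $x\geq d^2$, we have $s\geq2$. From $\Delta_s(1)=\Delta_{s-1}(1)s/(d+s)$ and the previous estimate,
\[
\frac{s}{4d}<\Delta_s(1)\leq\frac{2^{s-1}s}{d}.
\]
As $d\geq2^{8s}$, the ratio $\Delta_s(32)/\Delta_s(1)$ lies between $32^s/2$ and $32^s$. It follows that
\[
\frac{2^{s+4}s}{d}<\frac{2^{5s-3}s}{d}<\Delta_s(32)\leq\frac12.
\]
This is impossible, because $\Delta_s(32)$ is within $2^{s+4}s/d$ of an integer. Therefore $\Delta_r(1)>1/2$, and $x>d^{r+1}/(2\cdot r!)\geq d^{r/2}$.
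\end{IEEEproof}

\subsection{Proof of Lemma \ref{lemma:det}}\label{app:det}

\begin{IEEEproof}
We first put the program in a suitable determinantal form. It computes $\det{\bf M}({\bf X})$ for a matrix of order $\ell=O(s)$ whose entries are constants or entries of ${\bf X}$. Using one copy of ${\bf X}$ for each of the $h=\ell^2$ entries, write ${\bf M}({\bf X})={\bf M}_0+{\bf P}({\bf I}_h\otimes{\bf X}){\bf P}'$ with constant matrices ${\bf M}_0,{\bf P},{\bf P}'$. Then
\[
\det{\bf M}({\bf X})=\det\begin{pmatrix}{\bf I}_{htk}&({\bf I}_h\otimes{\bf X}){\bf P}'\\-{\bf P}&{\bf M}_0\end{pmatrix}.
\]
Let $c=a/k$, so that $c\geq h+\ell$ if $c_0$ is large. Padded with an identity matrix to order $ctk=at$, the last matrix takes the form ${\bf C}+({\bf I}_c\otimes{\bf X}){\bf C}'$, where ${\bf C}$ and ${\bf C}'$ are constant matrices over $R$.

Identify $F^k$ with $\gf(q^k)$. Let $\mu(x)\in F^{k\times tk}$ consist of the matrices of multiplication by $x,x^q,\ldots,x^{q^{t-1}}$. Let $\nu(x)\in F^{k\times k}$ have first row $x$ and all other rows zero. Define
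\[
f(x)=({\bf I}_c\otimes\mu(x)){\bf C}+({\bf I}_c\otimes\nu(x)){\bf C}'.
\]
Given a basis of a face $e$, stack its images under $\mu$ into ${\bf Z}$, and its images under $\nu$ into ${\bf Y}$. The matrix ${\bf Z}$ is invertible, being a Moore matrix written over $F$, and ${\bf X}={\bf Z}^{-1}{\bf Y}$ has row space $e$. After a fixed permutation of the rows, the stacked images under $f$ form the matrix
\[
({\bf I}_c\otimes{\bf Z})\big({\bf C}+({\bf I}_c\otimes{\bf X}){\bf C}'\big).
\]
Its determinant is $\det({\bf Z})^cz(e)=z(e)$, since $q-1$ divides $c$. If the permutation is odd, we negate one column of $f$.
\end{IEEEproof}

\subsection{Proof of Proposition \ref{prop:structures}}\label{app:structures}

We reserve a summand of $V$ for each pair of structures to obtain (b) and (c), and define the structures at random elsewhere to obtain (a).

\begin{IEEEproof}
Let $\omega_1=1,\omega_2,\ldots,\omega_\alpha$ be a basis of $\A$. In the module $W=\A^{\alpha^2}$, choose distinct unit vectors $v_0$ and $w_{gh}$, for $2\leq g\leq\alpha$ and $1\leq h\leq\alpha$. Let $\epsilon_1,\epsilon_2,\ldots$ be the unit vectors of another copy of $\A^{\alpha^2}$. Choose an $F$-linear bijection from $W$ to this copy with $\omega_hv_0\mapsto\epsilon_h$ and $w_{gh}\mapsto\omega_g\epsilon_h$. Pulling back the action gives a second module structure $\circ$ on $W$, in which
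\begin{equation}\label{eq:circ}
\omega_g\circ(\omega_hv_0)=w_{gh}\qquad\mbox{for }g\geq2.
\end{equation}

Write $V=V_0\oplus\bigoplus_{i\neq j}V_{ij}$ with $V_{ij}=W^\rho$, so that $\dim V_0\geq n/2$. On $V_{ij}$, structure $i$ is the original action and structure $j$ is $\circ$. This proves (b). It remains to define structure $i$ on the sum $V_i'$ of $V_0$ and the summands that do not involve $i$. Using the two modules of coprime dimensions, we find a module of dimension $\dim V_i'$ with a direct summand $\A^s$, where $s\geq n/(3\alpha)$. We transport it to $V_i'$ by a uniformly random linear bijection, independently for each $i$.

A face projects injectively into the sum of at most $t$ of the summands of $V$, and hence into $V_i'$ for at least $N-2t=5t\alpha$ values of $i$. For each of these, it fails to be $i$-free with probability at most $|\A|^tq^{-s}\leq q^{-n/(4\alpha)}$. There are at most $q^{tn}$ faces, so (a) holds with positive probability.

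To prove (c), let $x=(y_l+\lambda_lv)_l$ be the tuple of an $i$-flat given by a uniformly random $v$. We write the action in structure $j$ as $\circ$. If $x$ is counted in (c), its block in $\cT_j$ is $\{\sum_ls_l\circ x_l:s\in S\}$, where $S$ is a block of $\A^t$ that contains $F^t$ and has only free faces. Extend the unit vectors to a basis $s^{(1)},\ldots,s^{(k)}$ of $S$. As the block is not $i$-free while $x$ spans an $i$-free face,
\begin{equation}\label{eq:relation}
\sum_{p=1}^k\kappa_p\sum_{l=1}^ts_l^{(p)}\circ(y_l+\lambda_lv)=0
\end{equation}
for some $\kappa\in\A^k$ with $\kappa_p\neq0$ for some $p>t$. There are at most $|\A|^{tk+k}$ choices of the basis and of $\kappa$. We show that for each choice the linear part of (\ref{eq:relation}) is nonzero on $W$. It then has rank at least $\rho$ on $V_{ij}$, and the fraction in (c) is at most $|\A|^{tk+k}q^{-\rho}\leq\theta/N^2$.

For $s\in S$, let $u(s)$ be the class of $\sum_ls_l\circ(\lambda_lv_0)$ modulo $\A v_0$. By (\ref{eq:circ}), it is an $F$-linear combination of the $w_{gh}$, and it vanishes for $s\in F^t$. Suppose that $u(s)=0$ for some $s\in S\setminus F^t$. Choose $h$ such that the $\omega_h$-coordinates $c_l\in F$ of the $\lambda_l$ are not all zero. Then $\sum_lc_ls_l\in F$, and after subtracting a vector of $F^t$ from $s$ we have $\sum_lc_ls_l=0$. This equation defines a proper submodule of $\A^t$ that contains $s$ and a ridge of $F^t$. They span a face of $S$ that is not free, a contradiction.

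Thus $u(s^{(t+1)}),\ldots,u(s^{(k)})$ are linearly independent $F$-combinations of unit vectors, and so they are $\A$-independent. Hence $\sum_p\kappa_pu(s^{(p)})\neq0$, and the linear part of (\ref{eq:relation}) does not vanish at $v_0$.
\end{IEEEproof}

\subsection{Proof of Proposition \ref{prop:integral}}\label{app:integral}

We begin with an estimate that is also used in Appendix~\ref{app:step}.

\begin{lemma}\label{lemma:spread}
Identify each member of a $\beta$-bounded multiset of faces, or of blocks, with a fixed subspace $X_0$ of a space $X$. Extend each identification to a uniformly random linear map $\phi:X\to V$. If $x_1,\ldots,x_l\in X$ are linearly independent and their span meets $X_0$ in dimension less than $t$, then for every $w\in V^l$,
\[
\sum_\phi\Prob\{(\phi(x_1),\ldots,\phi(x_l))=w\}\leq\beta q^{(t-l)n}.
\]
\end{lemma}

\begin{IEEEproof}
Let the intersection have dimension $j$. Its image is prescribed and lies in at most $q^{(t-1-j)n}$ ridges, hence in at most $\beta q^{(t-j)n}$ members. Each of them contributes at most $q^{-(l-j)n}$.
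\end{IEEEproof}

Taking $l=t-1$ shows that, for a subspace of $X$ of dimension at most $2k$, the expected number of its images that contain a given ridge is at most $\Gamma\beta q^n$. We use the Chernoff bound in the following form: a sum of independent indicators with mean at most $\mu$ exceeds $6\mu$ with probability at most $2^{-6\mu}$.

The proof of Proposition~\ref{prop:integral} has four steps. We reduce to a problem modulo an integer $D$. We then use Lemma~\ref{lemma:det} to move every face into a sparse set, select a sparse family of generators on that set, and express $L$ through them.

\begin{IEEEproof}
\emph{Step 1: Reduction modulo $D$.} This step uses the local decoding argument of \cite{FLV}. Let $e$ be a face in a space of dimension $k+t$. For $0\leq i,j\leq t$, let $n_{ij}$ be the number of blocks that meet $e$ in dimension $j$ and contain a given face meeting $e$ in dimension $i$. The matrix $(n_{ij})$ is triangular with positive diagonal. Let $D\leq\Gamma$ be its determinant. By Cramer's rule, we can weight the blocks by integers of absolute value at most $\Gamma$, depending only on $j$, so that the boundary is $De$.

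Let $L'$ be a $\beta$-bounded integer function on faces, where $\beta\geq q^{-\sqrt n}$. For each face $e$, apply this construction in $|L'(e)|$ independent random $(k+t)$-dimensional spaces through $e$. Such a space is obtained by adding $k$ random vectors and conditioning on linear independence, which at most doubles probabilities. Lemma~\ref{lemma:spread} and the Chernoff bound show that $DL'$ is the boundary of a $\Gamma\beta$-bounded chain. Put $b=\lceil\sqrt n\rceil$. It now suffices to find a $\Gamma q^{-b/2}$-bounded chain whose boundary equals $L$ modulo $D$.

\emph{Step 2: Moving faces into a sparse set.} Let $R=\gf(q^b)$. Fix a face $e_0$ of $F^k$ and $z_0\in R^*$, and let $z$ be $z_0$ at $e_0$ and $1$ at all other faces. By Lemma~\ref{lemma:simple}, $z$ has an ABP whose size is polynomially bounded, independently of $b$ and $z_0$. Lemma~\ref{lemma:det} realizes $z$ by a map into $B=R^{a\times at}$, with $a$ polynomially bounded. The map is injective because $z$ never vanishes. Multiplying it on the right by elements of $\SL_{at}(R)$, we see that every face of $B$ with nonzero determinant lies in a block whose other faces all have determinant $1$.

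Choose a uniformly random surjective linear map $\pi:V\to B$, and let $G$ be the set of faces $e$ with $\det\pi(e)=1$. Independently for each face $e$ with $\det\pi(e)\neq0$, choose $\Psi(e)$ uniformly among the blocks through $e$ whose other faces all lie in $G$. We call $\Psi$ a \emph{router}. A uniform tuple in $V^t$ maps to a uniform square matrix over $R$. Hence $|G|\leq2q^{tn-b}$, and $\Psi$ is undefined on at most a fraction $2q^{-b}$ of the faces.

We claim that, with probability at least $1-q^{-n}$,
\begin{itemize}
\item[(R1)] the multiset of all blocks $\Psi(e)$ is $\Gamma$-bounded;
\item[(R2)] the multiset of the blocks $\Psi(e)$ with $L(e)\neq0$ is $q^{-b}$-bounded.
\end{itemize}
By the Chernoff bound it is enough to estimate the expected counts at each ridge, for fixed $\pi$.

Every ridge of a block $\Psi(e)$ has a stacked image of full rank $a(t-1)$, and at least half of all ridges have this property. These ridges are permuted transitively by the elements of $\GL(V)$ that induce on $B$ a right multiplication by an element of $\SL_{at}(R)$. That group preserves the distribution of $\Psi$. The expected count is therefore the same at all these ridges, and is at most $\Gamma q^n$ by double counting. This gives (R1).

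Next, a face $e$ with $\det\pi(e)\neq0$ and $k-t$ uniform vectors span an allowed block with probability at least $|B|^{-k}$, and conditionally on this the block is distributed as $\Psi(e)$. By Lemma~\ref{lemma:spread}, the expected count in (R2) is at most $|B|^k\Gamma\theta q^n\leq q^{n-b}/6$. This proves the claim.

\emph{Step 3: Sparse generators.} Let $u={k\brack t}$ and take $J=3un$ independent routers $\Psi_1,\ldots,\Psi_J$, with sets $G_1,\ldots,G_J$. The \emph{relations} of types $\{i\}$ and $\{i,j\}$, where $i<j$, are respectively the chains
\[
U-\sum_{e\subseteq U}\Psi_i(e)\quad(U\mbox{ a block}),\qquad\qquad\Psi_i(e)-\Psi_j(e)\quad(e\mbox{ a face}).
\]
A relation of type $I$, if it is defined, has its boundary supported on $G_I=\bigcup_{i\in I}G_i$.

For each type separately, examine the relations in a uniformly random order. Call a ridge \emph{saturated} once it lies in at least $q^{n-b/2}$ of the blocks listed in the selected relations of that type. Select a relation if it is defined, none of its listed blocks contains a saturated ridge, and its boundary modulo $D$ is outside the group generated by the boundaries already selected. The blocks listed in the selected relations form a $2q^{-b/2}$-bounded multiset. Each selection at least doubles a subgroup of $(\mathbb Z/D\mathbb Z)^{G_I}$. Hence there are at most $\Gamma q^{tn-b}$ selections and at most $\Gamma q^{(t-1)n-b/2}$ saturated ridges.

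Call a relation \emph{missed} if it is undefined or lists a block containing a ridge that is saturated at the end. The boundary of any other relation lies in the generated group. If (R1) holds for the routers involved, at most a fraction $\Gamma q^{-b/2}$ of the faces $e$ have $\Psi_i(e)$ undefined or containing a saturated ridge. The faces and ridges of a uniform block are uniform, so at most a fraction $\Gamma q^{-b/2}$ of the relations of the type are missed. The whole experiment is invariant under $\GL(V)$. Hence every individual relation is missed with probability at most $q^{-b/3}$.

These events are independent for disjoint types, and $2q^{kn}(J^2q^{-b/3})^n+Jq^{-n}<1$. We can therefore fix an outcome in which (R2) holds for all routers, each block is missed in fewer than $n$ types $\{i\}$, and no face is missed in $n$ pairwise disjoint types $\{i,j\}$.

\emph{Step 4: Conclusion.} Write $\equiv$ for congruence modulo multiples of $D$ and boundaries of selected relations. For each face $e$, discard the indices in a maximal disjoint family of types in which $e$ is missed. Fewer than $2n$ indices are discarded. For all remaining $i$, the blocks $\Psi_i(e)$ are defined and have congruent boundaries. Let $\Psi^*(e)$ be one of them.

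Since $J\geq n+2un$, every block $U$ has an index $i$ for which it is not missed and which none of its faces discards. Therefore $\partial U\equiv\sum_{e\subseteq U}\partial\Psi^*(e)$ for all $U$. As $L$ is a boundary, linearity gives $L\equiv\sum_eL(e)\,\partial\Psi^*(e)$. Modulo $D$, then, $L$ is the boundary of $\sum_eL(e)\Psi^*(e)$ plus a combination of selected relations with coefficients in $\{0,\ldots,D-1\}$. This chain is $\Gamma q^{-b/2}$-bounded by (R2) and Step 3.
\end{IEEEproof}

\subsection{Proof of Proposition \ref{prop:step}}\label{app:step}

We need a form of the Lov\'asz local lemma that also controls counts.

\begin{lemma}\label{lemma:LLL}
Consider finitely many independent random variables, and random objects each determined by at most three of them, with each variable used by at most $\Delta$ objects. Suppose that each \emph{bad event} is determined by at most six variables, and that the bad events using any one variable have total probability at most $1/24$. Suppose also that there are $T$ \emph{tests}, each of which counts the objects having some property, and that test $z$ has expected count at most $\mu_z$, where $\mu_z\geq\log_2(2T)$. Then in some outcome no bad event occurs and every test $z$ counts at most $36\Delta\mu_z$ objects.
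\end{lemma}

\begin{IEEEproof}
Give each bad event $E$ the weight $x_E=2\Prob\{E\}$. The product of $1-x_E$ over the bad events that use one of six given variables is at least $1/2$, so the local lemma applies. Moreover, conditioning on the absence of bad events multiplies the probability of any event by at most $\prod(1-x_E)^{-1}$, taken over the bad events that share a variable with it \cite{HSS}. If test $z$ counts more than $36\Delta\mu_z$ objects, it counts $r=\lceil11\mu_z\rceil$ objects with disjoint sets of variables. The conditional probability of this is at most $(2\mu_z)^r/r!\leq2^{-r}<1/T$.
\end{IEEEproof}

To prove Proposition~\ref{prop:step}, we first set aside the pieces that collide with $\cP$. We then rewrite the chain so that its relevant negative blocks are in general position, and cancel them by Lemma~\ref{lemma:insert}.

\begin{IEEEproof}
Let $(\cP,\Phi)$ be an $(i,\beta)$-state. Module notions refer to structure $i$ unless stated otherwise. We start with two observations.

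First, in any of the structures, if $\A$-independent vectors are extended by uniform random vectors to a list of length at most $4k$, the list fails to be $\A$-independent with probability at most
\begin{equation}\label{eq:generic}
|\A|^{4k}q^{-\rho}\leq\theta,
\end{equation}
by Proposition~\ref{prop:structures}(b).

Second, call ${\bf M}\in\A^{t\times l}$ \emph{split} if its rows are $\A$-independent. Every basis of an $i$-free face in the submodule generated by $w\in V^l$ has the form ${\bf M}w$ with ${\bf M}$ split. Since $\A$ is self-injective, a split matrix has a right inverse, so $w\mapsto{\bf M}w$ maps $V^l$ onto $V^t$. A split matrix also has at least $t$ nonzero columns, by counting. Now let $l\leq k$, and let $w$ consist of fewer than $t$ fixed vectors and otherwise of independent uniform vectors. After conditioning on all but a suitable one of the latter, ${\bf M}w$ is uniform on an $i$-flat. Hence (P3) gives
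\begin{equation}\label{eq:avoid}
\Prob\{\mbox{the submodule generated by $w$ has an $i$-free face covered by }\cP\}\leq\Gamma\beta.
\end{equation}

\emph{Step 1: Collisions.} Call a piece \emph{spoiled} if $\cP$ covers one of its $i$-free faces, and let $\cD$ be the set of blocks of $\cT_i$ in spoiled pieces. Applying (\ref{eq:avoid}) to a basis of a ridge and one random vector shows that $\cD$ is $\Gamma\beta$-bounded. Put $\cS=\cS_i\setminus\cD$ and $\Phi_1=\Phi+(\cS_i\cap\cD)$.

For a face $e$ of level $i$, (P1) gives $\partial\Phi_1(e)=1-\partial\cP(e)-\partial\cS(e)$. This equals $1$ if $e$ lies in a spoiled piece and is not covered by $\cP$, in which case we call $e$ a \emph{hole}. Otherwise it equals $0$.

\emph{Step 2: An exchange configuration.} In $\Omega=\gf(q^k)^2$, let $\Upsilon^+$ consist of the graphs of the maps $\sum_{j<t}c_jx^{q^j}$, and $\Upsilon^-$ of the graphs of the maps $x^{q^t}+\sum_{j<t}c_jx^{q^j}$. These are a lifted Gabidulin code and a translate of it. Each tiles the faces that meet $0\times\gf(q^k)$ trivially, and a block of one meets a block of the other in dimension at most $t$.

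Let $U_0\in\Upsilon^+$ be the graph of the zero map. For each face $e$ of $U_0$, let $U_e$ be the block of $\Upsilon^-$ through $e$. Attach to $\Omega$ a new copy $(\Omega_e,\Upsilon_e^+,\Upsilon_e^-)$, identifying its zero graph with $U_e$ and keeping it otherwise linearly independent of everything else. Let $M_e$ be the block of $\Upsilon_e^-$ through $e$, so that $M_e\cap\Omega=e$. In the resulting space, the blocks $U_0$ and $U_e$ cancel in the chain
\[
U_0+(\Upsilon^--\Upsilon^+)+\sum_{e\subseteq U_0}(\Upsilon_e^--\Upsilon_e^+).
\]
We call this chain the \emph{star}, and its at most $\Gamma$ signed blocks \emph{slots}. The $M_e$ are the \emph{end slots}, and have positive sign. The other slots are \emph{inner}. By construction:
\begin{itemize}
\item[(S1)] the boundary of the star is $\partial U_0$;
\item[(S2)] inner slots meet $U_0$ in dimension less than $t$, and $\Omega_e\cap U_0=e$;
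\item[(S3)] a face of a slot that is not contained in $U_0$ lies in exactly two slots, of opposite signs; if one is $M_e$, the other is an inner slot in $\Omega_e$.
\end{itemize}

We regard a chain as a multiset of signed blocks, called \emph{roots}. To \emph{expand} a root, identify it with $U_0$, extend this identification to a uniformly random linear map from the space of the star to $V$, and replace the root by the images of the slots, multiplied by its sign. This preserves the boundary if the map is injective on each slot. The map is given by independent variables. One lists the images of $k$ vectors completing $U_0$ to $\Omega$. For each $e$, one lists the images of $k-t$ vectors completing $e$ to $M_e$, and another those of $t$ vectors completing $U_e+M_e$ to $\Omega_e$. Each slot thus depends on at most three variables.

\emph{Step 3: Making the blocks free.} Expand all roots of $\Phi_1$ independently. The part of a slot inside its root lies in a face of level at most $i$, so it is $j$-free for some $j\leq i$. For one such $j$, declare it bad if the image of the slot is not a $j$-free block. This has probability at most $\theta$ by (\ref{eq:generic}). Use one test for each ridge, counting the slots whose images contain it. Lemmas~\ref{lemma:spread} and~\ref{lemma:LLL} give a $\Gamma\beta$-bounded chain with the same boundary as $\Phi_1$, each block of which is $j$-free for some $j\leq i$.

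Write this chain as $\Phi_2+\Phi_3$, where $\Phi_2$ is its restriction to the $i$-free blocks. All faces of blocks in $\Phi_3$ have level less than $i$. On faces of level $i$, therefore, $\partial\Phi_2$ is the indicator of the holes.

\emph{Step 4: Pairing.} At each face $e$ of level $i$, pair the positive and negative roots of $\Phi_2$ through $e$. One positive root is left over if $e$ is a hole, and none otherwise. Expand all roots of $\Phi_2$, letting two roots paired at $e$ share the variable that completes $e$ to an end slot. Their two end slots then cancel, and we delete them. Each single star is still mapped uniformly at random. From now on the sign of a slot includes that of its root, and we use the same letter for a slot and its image. The bad events are the following.
\begin{itemize}
\item[(B1)] A slot is not mapped to an $i$-free block, or a slot in $\Omega_e$, where $e$ has level $j<i$, is not mapped to a $j$-free block.
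\item[(B2)] For a negative inner slot $Q$, the module $\A Q$ has an $i$-free face covered by $\cP$.
\item[(B3)] For two negative inner slots $Q$ and $Q'$, the module $\A Q\cap\A Q'$ has an $i$-free face.
\end{itemize}
By (S2), (\ref{eq:generic}), and (\ref{eq:avoid}), each event (B1) or (B2) has probability at most $\Gamma\beta$. Let $w_Q\in V^k$ be the image of a fixed basis of $Q$. For a split ${\bf M}\in\A^{t\times k}$, every fibre of $w\mapsto{\bf M}w$ has $q^{(k-t)n}$ elements, so Lemma~\ref{lemma:spread} gives
\begin{equation}\label{eq:load}
\sum_{Q\ \mathrm{inner}}\Prob\{{\bf M}w_Q=x\}\leq\Gamma\beta\qquad\mbox{for every }x\in V^t.
\end{equation}
Fix $Q$. The event (B3) requires ${\bf M}w_Q={\bf M}'w_{Q'}$ for some split ${\bf M},{\bf M}'$. By (\ref{eq:load}), its total probability over all $Q'$ that share no variable with $Q$ is at most $\Gamma\beta$.

At most $\Gamma$ slots $Q'$ do share a variable with $Q$. Either the two lie in the same star, or they lie in the two copies $\Omega_e$ of a pair, which we regard as glued along their common end slot. In both cases they have no common face before being mapped to $V$. In the first case this follows from (S2) and (S3). In the second, a common face would lie in the end slot, and then $Q$ and $Q'$ would have opposite signs. Both slots lie in a space of dimension at most $4k$, whose map to $V$ is a uniform extension of the inclusion of the $i$-free root or of the $i$-free face $e$. With probability at least $1-\theta$, the image of a basis of this space is $\A$-independent. Then $\A Q\cap\A Q'=\A(Q\cap Q')$ has at most $|\A|^{t-1}$ elements, and (B3) does not occur.

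The bad events using any one variable thus have total probability at most $\Gamma\beta\leq1/24$. We use the ridge tests of Step 3, and a further test for every $j$ and every $j$-flat $\cZ$. It counts the negative inner slots $Q$ with ${\bf M}w_Q\in\cZ$ for some split ${\bf M}$. By (\ref{eq:load}), its expected count is at most $\Gamma\beta|\cZ|$. Since $|\cZ|\geq q^\rho$, this bound is large enough for Lemma~\ref{lemma:LLL}. We fix an outcome given by that lemma.

\emph{Step 5: Cancelling the negative slots.} For a negative inner slot $Q$, let $\cK_Q$ be the set of blocks of $\cT_i$ in $\A Q$. It tiles the $i$-free faces of $\A Q$. By (B2) and (B3), the sets $\cK_Q$ are disjoint subsets of $\cT_i\setminus\cD$. Lemma~\ref{lemma:insert} gives a tiling $\cK_Q'$ of the same faces that contains $Q$. Hence
\[
\cX=\cP+(\cT_i\setminus\cD)+\sum_Q(\cK_Q'-\cK_Q)
\]
is a packing that contains every negative inner slot and covers no hole. Remove these slots from $\cX$, and add every positive slot that has a face of level $i$. We claim that the result $\cX'$ is again a packing.

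By (S3) and the pairing, the faces of the remaining slots, other than faces of their roots, are matched in pairs: each occurrence in a positive slot is matched to an occurrence of the same face in a negative slot. A remaining negative end slot $M_e$ has $e$ of level less than $i$, and then by (B1) no slot in $\Omega_e$ has a face of level $i$. So each face of an added slot is either a hole, used only once, or is matched to its own occurrence in a removed slot. This proves the claim.

\emph{Step 6: The new state.} Let $\Theta$ be the signed sum of all remaining slots plus $\sum_Q(\cK_Q'-\cK_Q)$, so that $\partial\Theta=\partial\Phi_2$. Let $\Theta'$ be its restriction to the blocks having a face of level $i$, and put
\[
\cP'=\cP+\cS+\Theta',\qquad\Phi'=\Phi_3+\Theta-\Theta'.
\]
The chain $\cS+\Theta'$ is exactly the restriction of $\cX'\setminus\cP$ to the blocks having a face of level $i$. Hence $\cP'$ is a packing. Property (P1) holds for $i-1$ by construction. All faces of blocks in $\Theta$ are $i$-free, which gives (P2).

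The slots form a $\Gamma\beta$-bounded multiset by the ridge tests. If a block of $\cK_Q$ or $\cK_Q'$ contains a ridge, then $Q$ is counted by the test for the flat of that ridge, and $Q$ accounts for at most $\Gamma$ blocks. Thus $\Phi'$ is $\Gamma\beta$-bounded.

Finally, let $j<i$ and let $\cZ$ be a $j$-flat. Holes are not $j$-free. Hence a $j$-free face covered by $\cP'$ is covered by $\cP$, or is covered by $\cS_i$, or is an $i$-free face of $\A Q$ for a negative inner slot $Q$. The first case accounts for a fraction at most $\beta$ of $\cZ$, by (P3). The second accounts for at most $\theta\leq\beta$, by Proposition~\ref{prop:structures}(c), because no block of $\cS_i$ is $j$-free. The third accounts for at most $\Gamma\beta$, by the test for $\cZ$. This proves (P3), so $(\cP',\Phi')$ is an $(i-1,\Gamma\beta)$-state.
\end{IEEEproof}

\end{document}
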